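\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\w}{\omega}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Lat}{\mathbb{L}}
\newtheorem{mylem}{Lemma}
\newtheorem{mythm}{Theorem}
\newtheorem{myprop}{Proposition}
\theoremstyle{definition}
\newtheorem*{myrmk}{Remark}
\title{Six Prime Factors in Thin Orbits of Pythagorean Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\G\le SL(2,\Z)$ be finitely generated with critical exponent sufficiently close to $1$, and take a $\G$-orbit of Pythagorean triples $(x,y,z)$ on which $xyz/60$ has no local obstruction. We prove that $xyz/60$ is a product of six primes on a Zariski dense subset. Its saturation number is therefore $5$ or $6$; the previous upper bound was $26$. More generally, any fixed number of linear forms are simultaneously prime on such orbits while the hypotenuse is a product of two primes.
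\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection*{The Affine Sieve}
Let $\G\le SL(2,\Z)$ be finitely generated and Zariski dense, with critical exponent $\delta$. It is \emph{thin}, that is, of infinite index, exactly when $\delta<1$. Fix a primitive vector $x_0\in\Z^2$ and put $\cO=x_0\G$. Each $(c,d)\in\cO$ gives a Pythagorean triple $(x,y,z)=(d^2-c^2,2cd,c^2+d^2)$. Its hypotenuse, normalized area and normalized product of coordinates are
\[
z=c^2+d^2,\qquad \tfrac1{12}xy=\tfrac16cd(d-c)(d+c),\qquad \tfrac1{60}xyz=\tfrac1{30}cd(d-c)(d+c)(c^2+d^2).
\]
Let $f$ be one of these. The pair $(\cO,f)$ is \emph{primitive} if $f(\cO)$ contains a number coprime to any given positive integer. The \emph{saturation number} $R_0(\cO,f)$ is the least $R$ such that $f$ has at most $R$ prime factors, counted with multiplicity, on a Zariski dense subset of $\cO$. It is finite by the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS}.

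Counting irreducible factors gives the lower bounds $1$, $4$ and $5$. For $\G=SL(2,\Z)$ all three are attained. The first case is classical, the second is due to Green and Tao \cite{GT}, and the third was recently obtained by Achenjang and Woo \cite{AW}, following Green and Sawhney \cite{GS}. For thin groups the following bounds have been given. In each, $(\cO,f)$ is primitive and $\delta$ exceeds some $\delta_0<1$.

\begin{mythm}[Kontorovich \cite{K}, Kontorovich--Oh \cite{KO}]
For $f=z$, $\frac1{12}xy$, $\frac1{60}xyz$ one has $R_0(\cO,f)\le13$, $40$, $58$ respectively.
\end{mythm}

Bourgain and Kontorovich brought in bilinear forms and the dispersion method, and Hong and Kontorovich sharpened the use of the spectral gap.

\begin{mythm}[Bourgain--Kontorovich \cite{BK15}, Hong--Kontorovich \cite{HK}]
These bounds can be replaced by $4$, $25$, $37$.
\end{mythm}

Ehrman then combined the two approaches.

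\begin{mythm}[Ehrman \cite{Eh}]\label{t:ehr}
If $\G$ has no parabolic elements, they can be replaced by $4$, $18$, $26$, with $\delta_0=.984$, $.9955$, $.9963$ respectively.
\end{mythm}

These results feed a level of distribution into a weighted sieve. We instead detect the prime factors directly. Our main theorem brings the product of coordinates within one of its lower bound.

\begin{mythm}\label{t:main}
There is an absolute $\delta_0<1$ such that, if $\delta>\delta_0$ and $(\cO,f)$ is primitive, then
\[
R_0(\cO,f)\le\begin{cases}2&\text{if }f=z,\\ 4&\text{if }f=\frac1{12}xy,\\ 6&\text{if }f=\frac1{60}xyz.\end{cases}
\]
In particular $R_0(\cO,\frac1{60}xyz)\in\{5,6\}$.
\end{mythm}

The third case is the substantial one, since it requires the first two bounds to hold at the same points. It comes from the following statement. The \emph{$\cB$-part} of a nonzero integer is its largest divisor composed of primes dividing $\cB$.

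\begin{mythm}\label{t:gen}
For $k\ge1$ and $\epsilon_0>0$ there is $\delta_0<1$ with the following property. Let $\delta>\delta_0$, and let $L_1,\dots,L_k$ be nonzero, pairwise non-proportional integral binary linear forms. Then there is a multiple $\cB$ of $30$ such that the following holds for every primitive $x_1\in\Z^2$ at which no $L_i$ vanishes. Let $\fe_0,\fe_1,\dots,\fe_k$ be the $\cB$-parts of $|x_1|^2,L_1(x_1),\dots,L_k(x_1)$. For arbitrarily large $T$, at least $T^{2\delta}(\log T)^{-O(1)}$ points $w\in x_1\G$ with $|w|\le T$ satisfy
\[
|L_i(w)|=\fe_ip_i\quad(1\le i\le k),\qquad |w|^2=\fe_0pp',\qquad p<|w|^{\epsilon_0},
\]
with $p_1,\dots,p_k,p,p'$ prime.
\end{mythm}

\begin{myrmk}
Parabolic elements are allowed. We have not computed $\delta_0$, and our proof would give a value much closer to $1$ than those in Theorem \ref{t:ehr}. We do not reach the expected value $R_0=5$ for the product: the small factor $p$ is essential to the argument.
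\end{myrmk}

We identify $(c,d)$ with $c+id$ and look for orbit points $mn$, where $m$ and $n$ are Gaussian primes and $m$ is small. Cauchy--Schwarz in $n$ leads to pairs of orbit points $mn=v\w$ and $m'n=v'\w'$ with $\w,\w'\in\G$. The key observation is that $v'=v\sigma$, where $\sigma$ is a rational matrix of essentially bounded norm and small denominator. Many $\w$ share the same $\sigma$, and this lets us replace the primes $p_i$ by a simple model. The matrices $\sigma$ are also well spread out, and this lets us replace the orbit by a smooth function. Because the orbit is thin, both steps must save a power of $T$. So we first construct a weight on the primes which is Gowers uniform with a power saving.

Several ideas are borrowed. Writing orbit points as products and applying dispersion is from \cite{BK15}, and factors at many scales appear in \cite{BK14}. Gowers norms were combined with multiplication in quadratic fields in \cite{FH,GS}. Lemma \ref{l:lower} is a degree lowering argument in the sense of Peluse and Prendiville \cite{PP} (see also \cite{GrT}), and it finds additive structure among frequencies as Gowers does \cite{Go}. Models of the primes that include zeros of $L$-functions are used in \cite{Gr}. The Fourier decay in Lemma \ref{l:decay} follows Kaufman's method \cite{Ka}, and the use of a high moment of a short sum follows Matom\"aki and Radziwi\l\l\ \cite{MR}.

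\subsection*{Notation}
Vectors are rows. For a complex number $m$, $[m]$ is the real matrix of multiplication by $m$. We use Euclidean norms, and $\|\xi\|_{\mathbb T}$ is the distance from $\xi$ to $\Z$. We write $e(x)=e^{2\pi ix}$, and $\Lambda$ is the von Mangoldt function. From now on $c$ and $C$ are small and large positive constants which may change from line to line. The \emph{content} of an integral form is the gcd of its coefficients. Implied multiplicative constants may depend on all fixed data. Constants in exponents of $T$ never depend on $\G$, $x_1$ or the $L_i$.

\section{Background}
Assume throughout that $\delta>7/8$. Let $\G(q)=\{\g\in\G:\g\equiv I\bmod q\}$.

\subsection*{Strong Approximation}
\begin{myprop}[\cite{MVW}]\label{p:strong}
The closure of $\G$ in $SL(2,\widehat\Z)$ contains the principal congruence subgroup of some level $\cB$.
\end{myprop}

\subsection*{Super Approximation}
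By Lax and Phillips \cite{LP}, the spectrum of $\G(q)\backslash\mathbb H$ below $1/4$ consists of finitely many eigenvalues, and $\#\{\g\in\G:\|\g\|\le Z\}\sim c_\G Z^{2\delta}$ with $c_\G>0$.

\begin{myprop}[Gamburd \cite{Gam}]\label{p:gap}
After enlarging $\cB$, every $L^2$ eigenfunction on any $\G(q)\backslash\mathbb H$ with eigenvalue $s(1-s)$, $s\ge7/8$, is invariant under $\G(\cB)$.
\end{myprop}
\begin{proof}
Gamburd treats prime $q$, and a version for all $q$ is stated in \cite[\S1]{BKS}. We recall the argument, which goes back to \cite{SX}. Let $\varphi_1,\dots,\varphi_m$ be an orthonormal basis of an irreducible $\G$-subspace of such an eigenspace, with $q$ minimal. Irreducible representations of $SL(2,\widehat\Z)$ of level $q$ have dimension $\gg q^{1-\epsilon}$. Inducing from the closure of $\G$ gives $m\gg q^{1-\epsilon}$.

The function $u=(\sum|\varphi_j|^2)^{1/2}$ lives on $\G\backslash\mathbb H$, where $\int u^2\gg m/q^3$ and $\int|\nabla u|^2\le\frac7{64}\int u^2$. Since the essential spectrum starts at $1/4$, a fixed compact set carries a fixed proportion of $\int u^2$. It thus contains a point $\tau$ with $u(\tau)^2\gg m/q^3$. Bessel's inequality, for the periodized indicator of the ball of area $V=q^3$ about $\tau$, gives
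\[
V^{2s}u(\tau)^2\ll V\sum_{\g\in\G(q),\ \|\g\|\ll V}\|\g\|^{-1}\ll V^{1+\epsilon},
\]
because $\G(q)$ has $O(x^\epsilon(1+x/q+x^2/q^3))$ elements of norm at most $x$. Hence $m\ll q^{3/4+\epsilon}$, and $q$ is bounded.
\end{proof}

\subsection*{Counting in Thin Groups}
\begin{mylem}\label{l:count}
There is an absolute $c_0>0$ with the following property. Let $\G_1=\G(q_0)$ with $\cB\mid q_0$. Let $A,Z\ge1$, and let $W:M_2(\R)\to[0,1]$ be $A$-Lipschitz and supported in $\|g\|\le A$. Uniformly in $q\ge1$ and $\g_0\in\G_1$,
\[
\sum_{\g\in\g_0\G_1(q)}W(\g/Z)=\frac1{[\G_1:\G_1(q)]}\sum_{\g\in\G_1}W(\g/Z)+O(A^4Z^{2-c_0}).
\]
The same holds for $\G_1=SL(2,\Z)$, and then the sum on the right may be replaced by $\int_{SL(2,\R)}W(g/Z)\,dg$ for a suitable Haar measure.
\end{mylem}
\begin{proof}
This is the unfolding argument of \cite{BKS}. Average $W(g_1^{-1}\g g_2/Z)$ over $g_1,g_2$ against a bump function of radius $\epsilon$ about $I$. This changes the sums by $O(\epsilon A^4Z^2)$. The difference between the left side and the main term becomes $\int W(g/Z)\langle\Psi_1,g\Psi_2\rangle\,dg$. Here $\Psi_1,\Psi_2\in L^2(\G_1(q)\backslash SL(2,\R))$ have Sobolev norms $\epsilon^{-O(1)}$, and $\Psi_1$ is orthogonal to the $\G_1$-invariant functions. By Proposition \ref{p:gap} and the decay of matrix coefficients \cite{CHH}, $\langle\Psi_1,g\Psi_2\rangle\ll\epsilon^{-O(1)}\|g\|^{-1/5}$. The integral is therefore $\ll\epsilon^{-O(1)}(AZ)^{9/5}$, and we take $\epsilon=Z^{-c_0}$. For $SL(2,\Z)$, use Selberg's $3/16$ theorem on the orthogonal complement of the constants.
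\end{proof}

\subsection*{Primes}
We use three classical facts. In the first two, $\mathcal Z(V)$ is the multiset of nontrivial zeros $\rho$ with $|\operatorname{Im}\rho|\le2V$ of the primitive Dirichlet $L$-functions of conductor at most $V$.
\begin{itemize}
\item[(P1)] (Landau--Page, see \cite[Ch.~5]{IK}.) For an absolute $c_1>0$, at most one $\rho\in\mathcal Z(V)$ has $\operatorname{Re}\rho>1-2c_1/\log V$.
\item[(P2)] (Gallagher \cite{Gal}.) The number of $\rho\in\mathcal Z(V)$ with $\operatorname{Re}\rho\ge\sigma$ is $O(V^{C(1-\sigma)})$.
\item[(P3)] (Mitsui \cite{Mi}.) Fix $A$, and let $q\le(\log N)^A$. The sum of $\log|n|^2$ over Gaussian primes $n$ in a reduced class modulo $q$ and in a sector $S$ of the disc $|n|\le N$ is $4|S|/(\pi|(\Z[i]/q)^\times|)+O(N^2e^{-c\sqrt{\log N}})$.
\end{itemize}

\subsection*{Gowers Norms}
Put $\Delta_hg(x)=g(x+h)\overline{g(x)}$ and $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_s}$. For $g$ supported on an interval of $O(N)$ integers, let
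\[
\|g\|_{s,N}^{2^s}=N^{-s-1}\sum_{x\in\Z}\sum_{\mathbf h\in\Z^s}\Delta_{\mathbf h}g(x),\qquad\widehat g(\xi)=\sum_xg(x)e(-x\xi).
\]
For $s\ge2$ this is a norm, unchanged on multiplying $g$ by $e(x\xi)$. We use two standard inequalities \cite[Appendix B]{GT}:
\begin{align}
\Big|\sum_{x,\mathbf h}\prod_{\iota\in\{0,1\}^s}g_\iota(x+\iota\cdot\mathbf h)\Big|&\le N^{s+1}\prod_\iota\|g_\iota\|_{s,N},\label{e:gcs}\\
\Big|\sum_{y_1,\dots,y_s=O(N)}g(x+y_1+\dots+y_s)\prod_{j=1}^sb_j(\mathbf y)\Big|&\ll N^s\|g\|_{s,N}.\label{e:box}
\end{align}
In \eqref{e:box}, $s\ge2$, $|b_j|\le1$, and $b_j$ does not depend on $y_j$.

For $F:(N,2N]\to[-1,1]$, extended by zero, the \emph{dual function} is
\[
D_sF(x)=N^{-s}\sum_{\mathbf y\in\Z^s}\prod_{\iota\ne0}F(x+\iota\cdot\mathbf y).
\]
It is bounded, and $\sum_xF(x)D_sF(x)=N\|F\|_{s,N}^{2^s}$. If $g$ is supported on an interval $I$ of $L$ integers and $mL\ll N$, then for every $x$
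\begin{equation}\label{e:local}
\sum_ng(n)D_sF(x+mn)\ll L\|g\|_{s,L}.
\end{equation}
Indeed, replace $y_j$ by $y_j+mh_j$ and average over $h_j\in I-n$. For each of the $O(N^s)$ relevant $\mathbf y$, the sum over $n$ and $\mathbf h$ has the form \eqref{e:gcs}.

\section{Sieving Preliminaries}
\subsection*{A weight on the primes}
Heath-Brown's model \cite{HB} for $\Lambda$ is the sum of Ramanujan sums
\begin{equation}\label{e:theta}
\theta_Q(x)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(x)=\sum_{q\le Q}\mu^2(q)\prod_{p\mid q}\frac{1-p1_{p\mid x}}{p-1}.
\end{equation}
It has the form $\sum_{d\mid x,\,d\le Q}\varrho_d$ with $\varrho_d\ll\log^2(2Q)$. The mean of $c_r$ on the class $a\bmod q$ is $c_r(a)1_{r\mid q}$. So for $q\le Q$ and any interval $I$,
\begin{equation}\label{e:thetaAP}
\sum_{x\in I,\ x\equiv a\,(q)}\theta_Q(x)=1_{(a,q)=1}\frac{|I|}{\varphi(q)}+O(Q^2).
\end{equation}

\begin{mythm}\label{t:weight}
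Let $t\ge3$. There is $c>0$ such that, for arbitrarily large $T$, there is a real function $\lambda\ll\log T$ supported on the primes with the following property. Let $\ell_1,\dots,\ell_t$ be pairwise non-proportional integral binary linear forms with contents $O(1)$ and coefficients of size at most $T^c$. Suppose they are positive on a convex set $\cK\subset[-T,T]^2$. Then for $1\le Q\le T^c$ and all $f_1,\dots,f_t\in\{\lambda,\theta_Q\}$,
\[
\sum_{u\in\cK\cap\Z^2}\prod_{j=1}^tf_j(\ell_j(u))=\mathfrak S|\cK|+O\big(T^\epsilon Q^{-1/2}|\cK|+T^{2-c}\big),
\]
where $\mathfrak S$ depends only on the forms.
\end{mythm}

The proof takes three lemmas.

\begin{mylem}\label{l:lower}
For $s\ge2$ there is $C$ with the following property. Let $F:(N,2N]\to[-1,1]$, $0<\rho\le\frac12$ and $\rho^{-C}\le M\le N^{1/2}$. Suppose that
\begin{equation}\label{e:II}
\Big|\sum_{M<m\le2M}\ \sum_{1\le n\le2N/M}\alpha_m\beta_nD_sF(mn)\Big|\ge\rho N
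\end{equation}
for some $|\alpha_m|,|\beta_n|\le1$. If $s\ge3$, then $\|F\|_{s-1,N}\ge M^{-C}$. If $s=2$, then $|\sum_{x\in\mathcal P}F(x)|\ge M^{-C}N$ for some arithmetic progression $\mathcal P$ of difference at most $M^C$.
\end{mylem}
\begin{proof}
We may assume that $\beta$ is real. Put $r=s-2$, $L=2N/M$ and $\rho_1=\rho^{2^r}$. With $G_{y,y'}(x)=F(x+y)F(x+y')F(x+y+y')$, we have for $r\ge1$
\[
D_sF=N^{-2}\sum_{y,y'}G_{y,y'}\,D_r(\Delta_y\Delta_{y'}F).
\]
Apply \eqref{e:local} with $g(n)=\beta_nG_{y,y'}(mn)$. Then use H\"older's inequality in $m,y,y'$, and sum over $y,y'$. This gives
\[
\sum_{\mathbf h\in[-L,L]^r}\ \sum_m\Big|\sum_n\Delta_{\mathbf h}\beta(n)\,D_2(\Delta_{m\mathbf h}F)(mn)\Big|\gg\rho_1ML^{r+1},
\]
which is immediate when $r=0$. Hence, for $\gg\rho_1L^r$ values of $\mathbf h$, the inner sum is $\gg\rho_1L$ for $\gg\rho_1M$ values of $m$.

Fix such an $\mathbf h$, and write $F_m=\Delta_{m\mathbf h}F$ and $\beta'=\Delta_{\mathbf h}\beta$. We have $D_2F_m(x)=N^{-2}\int_0^1|\widehat F_m(\xi)|^2\widehat F_m(\xi)e(x\xi)\,d\xi$ and $\int_0^1|\widehat F_m|^2\ll N$. So each of these $m$ has a frequency $\xi_m$ with
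\[
|\widehat F_m(\xi_m)|\gg\rho_1N,\qquad|\widehat{\beta'}(m\xi_m)|\gg\rho_1L.
\]
By the large sieve, the set where $|\widehat{\beta'}|\gg\rho_1L$ is covered by $O(\rho_1^{-2})$ intervals of length $1/L$. Thus there are $\vartheta$ and a set $\mathcal S$ of $\gg\rho_1^3M$ of these $m$ with
\begin{equation}\label{e:freq}
\|m\xi_m-\vartheta\|_{\mathbb T}\le1/L\qquad(m\in\mathcal S).
\end{equation}

Put $g_y(m)=1_{\mathcal S}(m)e(-y\xi_m)$. Then
\[
\rho_1^5MN^2\ll\sum_{m\in\mathcal S}|\widehat F_m(\xi_m)|^2=\sum_{|y|\le N}\sum_{m,x}g_y(m)\prod_{\iota\in\{0,1\}^r}\Delta_yF(x+m\,\iota\cdot\mathbf h).
\]
Let $t=2^r+1$. Write $m=m_*+\sum_\iota m_\iota$, average over $1\le m_\iota\le M$, and replace $x$ by $x-\sum_\iota m_\iota\,\iota\cdot\mathbf h$. The factor indexed by $\iota$ no longer depends on $m_\iota$, and still $x=O(N)$. By \eqref{e:box}, the right side is $\ll MN\sum_y\|g_y\|_{t,M}$. Apply H\"older's inequality, expand the norm and sum over $y$:
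\[
\rho^{O(1)}M^{t+1}\le\sum\min\Big(1,\ N^{-1}\Big\|\sum_{\iota\in\{0,1\}^t}(-1)^{|\iota|}\xi_{m+\iota\cdot\mathbf a}\Big\|_{\mathbb T}^{-1}\Big).
\]
The outer sum is over cubes $(m+\iota\cdot\mathbf a)_\iota$ in $\mathcal S$. Only $O(M^t)$ of them have some $a_j=0$. If $C$ is large, we therefore find a cube with all $a_j\ne0$ whose alternating sum lies within $\rho^{-O(1)}/N$ of an integer.

Multiply that sum by $\Pi=\prod_\iota(m+\iota\cdot\mathbf a)$ and use \eqref{e:freq}. We get $\|q\vartheta\|_{\mathbb T}\le M^{O(1)}/N$, where
\[
q=\Pi\sum_\iota\frac{(-1)^{|\iota|}}{m+\iota\cdot\mathbf a}.
\]
This integer has size at most $M^{O(1)}$. It is nonzero because the $t$-th derivative of $1/x$ has constant sign for $x>0$. By \eqref{e:freq} again, every $\xi_m$ with $m\in\mathcal S$ lies within $M^{O(1)}/N$ of a rational with denominator at most $M^{O(1)}$.

If $r=0$, partial summation finishes the proof. If $r\ge1$, let $\mathbf h$ vary and pigeonhole $m$ and $\xi_m$. This gives a single $\xi$ with $|\widehat{\Delta_{\mathbf y}F}(\xi)|\gg\rho_1N$ for at least $M^{-O(1)}N^r$ vectors $\mathbf y$. Finally, \eqref{e:gcs} gives $\sum_{\mathbf y\in\Z^r}|\widehat{\Delta_{\mathbf y}F}(\xi)|^2\le N^{r+2}\|F\|_{r+1,N}^{2^{r+1}}$.
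\end{proof}

A \emph{twist} is a function $\psi(x)=\chi(x)(x/N)^{ij}$, where $j\in\Z$ and $\chi$ is a Dirichlet character modulo $q$. Its \emph{height} is $\max(q,|j|)$.

\begin{mylem}\label{l:crit}
For $s\ge2$ and $\kappa>0$ there is $c>0$ such that the following holds for large $N$. Let
\[
F=\Big(a\Lambda+\theta_P\sum_\psi a_\psi\psi\Big)1_{(N,2N]}
\]
be real, where $|a|+\sum|a_\psi|\le10$, and where $P$ and the heights of the twists are at most $N^{1/10}$. If $|\sum_{x\in\mathcal P}F(x)|\le N^{1-\kappa}$ for all progressions $\mathcal P$ of difference at most $N^\kappa$, then $\|F\|_{s,N}\le N^{-c}$.
\end{mylem}
\begin{proof}
We use induction on $s$. Let $D$ be the dual function of order $s$ of $N^{-\epsilon}F$. Let $C_1$ be large in terms of $s$, let $M_0$ be a sufficiently small power of $N$, and put $L_0=M_0^{C_1}$. Apply Lemma \ref{l:lower}, using the hypothesis if $s=2$ and the case $s-1$ otherwise. It shows that every bilinear sum \eqref{e:II} with $M_0\le M\le L_0^3$ is $O(NM_0^{-c})$. It suffices to deduce that $\sum FD\ll N^{1+\epsilon}M_0^{-c}$.

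We first show that a smooth variable can be given a small prime factor. Fix $q\le N$. Let $u(l)$ be the average of $p1_{p\mid l}$ over the primes $p\in(M_0,2M_0]$ not dividing $q$. For any $l_0$, any $L\ge L_0$ and any interval $I$ of length at most $L$, we claim that
\begin{equation}\label{e:u}
\big\|(u(l_0+q\,\cdot)-1)1_I\big\|_{s,L}^{2^s}\ll M_0^{-1/2}.
\end{equation}
Expand the norm, with one prime at each vertex of the cube. Up to $O(M_0^{O(1)}/L)$, the average over cubes is a bounded multiple of a product of local averages, one for each distinct prime. A prime occurring at one vertex contributes $0$. A prime occurring at $j\ge2$ vertices contributes $O(M_0^{j-2})$, since any two vertices are independent modulo $p$. Such a coincidence has probability $O((\log M_0/M_0)^{j-1})$. This proves \eqref{e:u}. By \eqref{e:local}, if $dqL\ll N$, then inserting $u(l)$ into a sum of $D(dl)$ over $l\in l_0+qI$ costs $O(LM_0^{-c})$.

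Now consider $\theta_P\psi$, where $\psi$ has modulus $q$. Its contribution is $\sum_{d\le P}\varrho_d\sum_l\psi(dl)D(dl)$, with $N<dl\le2N$. Split $l$ into progressions of difference $q$ and length about $N^{1/2}$. On each of these, $\psi(dl)$ is constant up to $O(N^{-1/5})$. So we may insert $u(l)$ at an acceptable cost. Write $l=pl'$ and separate the variables in $N<pl'd\le2N$ by Perron's formula. The result is a combination of sums \eqref{e:II} with $m=p$, $n=dl'$ and total weight $O(N^\epsilon)$.

For $\Lambda$, use Heath-Brown's identity \cite[Proposition 13.3]{IK} with all M\"obius variables at most $L_0$, and split all variables dyadically. If every variable is at most $2L_0$, some subproduct lies between $L_0$ and $O(L_0^2)$, and we take it as $m$. Otherwise some variable $l\ge L_0$ has weight $1$ or $\log l$. We insert $u(l)$, with $q=1$ and partial summation for the logarithm, and take $m=p$. In both cases Perron's formula again leaves sums \eqref{e:II} with total weight $O(N^\epsilon)$.
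\end{proof}

We cannot apply this to $\Lambda-\theta_P$ directly, because zeros near the line $\operatorname{Re}\rho=1$ would bias it in progressions. We cancel that bias by reweighting the primes.

\begin{mylem}\label{l:lambda}
For $s\ge2$ and $0<\kappa\le1/20$ there is $c>0$ with the following property. For arbitrarily large $T$ there is a real $\lambda\ll\log T$, supported on the primes, such that
\[
\|(\lambda-\theta_P)1_{(N,2N]}\|_{s,N}\le T^{-c},\qquad P=T^\kappa,
\]
for every power of two $N\in[T^{1/2},T^2]$.
\end{mylem}
\begin{proof}
As in \cite{Ma}, there are arbitrarily large $V$ such that no $\rho\in\mathcal Z(V)$ has $\operatorname{Re}\rho>1-c_1/\log V$. Indeed, if there is such a zero, increase $V$ until equality holds and apply (P1). Take such a $V$ and put $T=V^{C_2}$, with $C_2\ge3/\kappa$ large.

Put $y=\log(x/N)$. The twists with primitive $\chi$ are the characters of the group $\mathbb G=\widehat\Z^\times\times\R/2\pi\Z$, to which we give Haar probability measure. Fix a real smooth $W_0$ supported in $|y|<3$ and equal to $1$ for $|y|\le2$. Let $E=\sum a_\psi\psi$, summed over the characters of height at most $V$, where
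\[
2\pi a_\psi=\sum_x\frac{\Lambda(x)}x\overline{\psi(x)}W_0(y)-1_{\chi=1}\int W_0(y)e^{-ijy}\,dy.
\]
Then $E$ is real. The explicit formula, (P2) and the choice of $V$ give
\[
\sum|a_\psi|\ll\sum_{\rho\in\mathcal Z(V)}N^{\operatorname{Re}\rho-1}+o(1)\ll e^{-cC_2}+o(1).
\]
So $\sum|a_\psi|\le\frac12$ if $C_2$ is large.

Let $V_1\le V^{1/2}$ be a fixed power of $V$. Consider a progression in $(N,2N]$ lying in the class $a\bmod q$, where $q\le V_1$ is its difference. We approximate its indicator by $N\phi(x)/x$, where $\phi=1_{x\equiv a\,(q)}g(y)$ and $g$ is smooth at scale $1/V_1$. In the sums below this costs $O(N^{1+\epsilon}/V_1)$. As a function on $\mathbb G$, $\phi$ has its Fourier series supported on heights at most $V_1^2$, up to a negligible error. The definition of $E$ and \eqref{e:thetaAP} now give
\begin{equation}\label{e:test}
\sum_x\frac{\Lambda\phi}x=2\pi\int_{\mathbb G}(1+E)\phi+O(N^{-1/3}),\qquad
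\sum_x\frac{\theta_P\psi\phi}x=2\pi\int_{\mathbb G}\psi\phi+O(N^{-1/3}),
\end{equation}
for every twist $\psi$ of height at most $V^2$. This includes the case $(a,q)>1$, when $\phi$ vanishes on $\mathbb G$. By Lemma \ref{l:crit},
\begin{equation}\label{e:stage}
\|(\Lambda-\theta_P(1+E))1_{(N,2N]}\|_{s,N}\le N^{-c}.
\end{equation}

Let $V'$ be a small power of $V$, and let $\Pi$ be the projection onto the characters of height at most $V'$. The map $B\mapsto\Pi(EB)$ has norm at most $\frac12$ for the $\ell^1$ norm of Fourier coefficients. So $B+\Pi(EB)=1$ has a real solution $B=\Pi B$ of norm at most $2$. Write
\[
\Lambda B-\theta_P=\big(\Lambda-\theta_P(1+E)\big)B+\theta_P\big((1+E)B-1\big).
\]
On $(N,2N]$, the function $B$ is a superposition of linear phases with total weight $V'^{O(1)}$. If $V'$ is small enough, \eqref{e:stage} gives a power saving for the norm of the first term. Since $\Pi((1+E)B-1)=0$, we may use \eqref{e:test} with $V_1^2=V'$ to see that Lemma \ref{l:crit} applies to the second term. On $(N,2N]$, let $\lambda$ be the restriction of $\Lambda B$ to the primes. The higher prime powers number $O(N^{1/2})$ and contribute $O(N^{-c})$ to the norm. Outside these intervals put $\lambda=0$.
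\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weight}]
Apply Lemma \ref{l:lambda} with $s=t-1$ and $P=T^{1/(20t)}$. Let $N\asymp T^{1+c}$ be a power of two exceeding the forms on $\cK$. Then $g=(\lambda-\theta_P)1_{[1,N]}$ has $\|g\|_{s,N}\ll T^{-c_2}$, with $c_2>0$ independent of $c$.

Restrict all functions to $[1,N]$, and suppose that one factor, say the first, is $g$. For $j\ge2$ take a nonzero integral zero $u_j=O(T^c)$ of $\ell_j$. Translating $\cK$ by $\sum h_ju_j$, with $1\le h_j\le T^{1-3c}$, changes the sum by $O(T^{2-2c+\epsilon})$. Average over the $h_j$ and fix $u$. The $j$-th factor does not depend on $h_j$. So \eqref{e:box}, in the variables $y_j=h_j\ell_1(u_j)$, bounds the average by $T^{O(c)-c_2}$. If $c$ is small, we may therefore replace every $\lambda$ by $\theta_P$ at a cost of $O(T^{2-c})$.

Expand each factor by \eqref{e:theta} and count lattice points in residue classes. We obtain
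\[
|\cK|\sum_{q_1,\dots,q_t}\prod_p\varepsilon_p+O(TP^{2t}),\qquad\varepsilon_p=p^{-2}\sum_{u\bmod p}\ \prod_{j:\,p\mid q_j}\frac{1-p1_{p\mid\ell_j(u)}}{p-1},
\]
where each $q_j$ runs over squarefree numbers up to $P$ or $Q$. For $p\mid q_1\cdots q_t$ we have $\varepsilon_p\ll1/p$, because the contents are bounded. We have $\varepsilon_p\ll1/p^2$ unless two forms are proportional modulo $p$, and the primes where that happens divide a nonzero integer of size $T^{O(1)}$. Let $\mathfrak S$ be the sum over all squarefree $q_j$. Each added term has $\operatorname{lcm}(q_j)>Q$, so by Rankin's trick these terms total $O(T^\epsilon Q^{-1/2})$.
\end{proof}

\subsection*{Constructing the sequence}
Take the data of Theorem \ref{t:gen}. Enlarge $\cB$ to be divisible by $30(k+1)!$ and by the pairwise resultants of $L_1,\dots,L_k,|w|^2$. Put $q_0=\cB\fe_0\cdots\fe_k$, and replace $\G$ by $\G(q_0)$. Let $\cV$ be the set of primitive vectors congruent to $x_1$ modulo $q_0$, and let $c_\cV>0$ be its density. It is $\G$-invariant.

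Fix a hyperbolic $\g_*\in\G$ with positive eigenvalues. Let $v_+,v_-$ be expanding and contracting eigenvectors with $\det(v_+,v_-)=1$, and put
\[
\cC=\{s(v_++xv_-):s>0,\ |x|\le1\}.
\]
Let $\cC'$ be the subcone with $|x|\le\frac12$. The slopes of $v_\pm$ are irrational. After rescaling $v_\pm$, changing signs of the $L_i$, and moving $x_1$ by a power of $\g_*$, we may therefore assume that $x_1\in\cC$ and that $L_i(v)\ge c|v|$ on $\cC$.

\begin{mylem}\label{l:block}
For each $Z\ge1$ there is $\Omega_Z\subset\G$ with $|\Omega_Z|\gg Z^{2\delta}$ such that every $\w\in\Omega_Z$ has $\|\w\|\asymp Z$, $\cC\w\subset\cC'$, and $|v\w|\asymp Z|v|$ for $v\in\cC$.
\end{mylem}
\begin{proof}
Use the basis $v_\pm$, and fix four elements of $\G$ spanning $M_2(\R)$. There are $\gg Z^{2\delta}$ elements $\g\in\G$ of norm $\asymp Z$. For each, we can choose $s,s'$ among the four so that the first entry of $s\g s'$ has size $\gg Z$. For a fixed large $n$, the element $\g_*^ns\g s'\g_*^n$ then has the required properties, except that it may map $\cC$ into $-\cC'$. In that case, multiply it by one fixed element which does the same.
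\end{proof}

Let $T$ and $\lambda$ come from Theorem \ref{t:weight} with $t=4k$. Put $\eta=1-\delta_0$, and choose in turn
\begin{equation}\label{e:par}
Y,\quad M,\quad H,\quad U,\quad Q,\quad T^\eta.
\end{equation}
Each is a fixed positive power of $T$, whose exponent is sufficiently small in terms of $k$, $\epsilon_0$ and the preceding exponents. We write $A\lesssim B$ for $A\ll T^{O(\eta)}B$. The symbol $\cL$ denotes a fixed power of $\log T$, not always the same, and $A\approx B$ means $B/\cL\le A\le\cL B$.

Put $X=UM$. Let $Y_j=Y^{2^{1-j}}$ for $1\le j\le J$, where $2\le Y_J<4$, so that $J\ll\log\log T$. Define $Y_0$ by $XY_0Y_1\cdots Y_J=T$. Fix $W\in C_c^\infty(M_2(\R))$ with values in $[0,1]$, equal to $1$ on all the sets $Z^{-1}\Omega_Z$, and such that $x_1g$ lies in the interior of $\cC$ for $g\in\operatorname{supp}W$.

Choose $\g\in\G$ at random with probability proportional to $W(\g/X)$. Independently, choose each $\w_j$ uniformly from $\Omega_{Y_j}$. Put $v_0=x_1\g$ and
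\[
a(v)=X^2\,\Prob(v_0=v),\qquad\nu(w)=T^2\,\Prob(v_0\w_0\w_1\cdots\w_J=w).
\]
Thus $\nu$ is supported on points $w\in x_1\G$ with $|w|\approx T$. The matrices in $SL(2,\Z)$ sending $x_1$ to $v$ form a progression with difference $\asymp|v|$, so $a\ll X^{2-2\delta}$.

\begin{mylem}\label{l:prod}
Let $\w=\w_i\cdots\w_j$ and $Z=Y_i\cdots Y_j$. Then $\|\w\|\approx Z$, and $|v\w|\approx Z|v|$ for $v\in\cC$. If $\zeta\in\cC\w$ is a unit vector, then
\begin{equation}\label{e:frame}
\w=g\operatorname{diag}(Z,Z^{-1})[\zeta]\quad\text{with}\quad\|g\|\le\cL.
\end{equation}
For every $\zeta$ we have $\Prob(\zeta\in\cC\w)\le\cL Z^{-2\delta}$. In particular, each value of $\w$ has probability at most $\cL Z^{-2\delta}$, and $\nu\le\cL T^{2-2\delta}$.
\end{mylem}
\begin{proof}
The first claim holds because $C^J\le\cL$. The rows of $[\zeta]\w^{-1}$ have lengths at most $\cL/Z$ and $\cL Z$, which gives \eqref{e:frame}. For a single factor we even have $\|g\|\ll1$. So two values of $\w_j$ with $\zeta\in\cC\w_j$ have a bounded quotient, and there are $O(1)$ of them. Repeating this with $\zeta\w_j^{-1}$, and so on, shows that at most $C^{J+1}$ tuples have $\zeta\in\cC\w$.
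\end{proof}

Next we smooth $\nu$. Let $\varkappa$ be a fixed smooth even probability density on the unit disc, rescaled to radius $X/H$. Put
\[
a^\flat(v)=c_\cV^{-1}\sum_{v'}a(v')\varkappa(v-v'),\qquad b(w)=(T/X)^2\,\E\,a^\flat\big(w(\w_0\cdots\w_J)^{-1}\big).
\]
Let $v^\flat\in\cC$ be $v_0$ plus an independent vector with density $\varkappa$, and put $w_j=v^\flat\w_0\cdots\w_j$. Then $c_\cV T^{-2}b$ is the density of $w_J$.

\subsection*{Setting up the dispersion method}
Let $\fP$ be the set of $m\in\Z[i]$ of prime norm with
\[
M<|m|\le2M,\qquad m\equiv1\bmod q_0,\qquad\operatorname{Im}m>0.
\]
Its elements have distinct norms, and $|\fP|\asymp M^2/\log M$ by (P3).

Let $\mathfrak z$ be the gcd in $\Z[i]$ of $x_1$ and a high power of $\cB$, so that $|\mathfrak z|^2=\fe_0$. Fix an annulus $\mathcal N$ about $0$, on which $|n|\approx T/M$, containing $w/m$ whenever $m\in\fP$ and $w$ lies in the support of $\nu$ or $b$. Put $\beta_n=\log|n'|^2$ if $n=\mathfrak zn'\in\mathcal N$, where $n'$ has prime norm and $n'\equiv x_1/\mathfrak z\bmod q_0$. Otherwise put $\beta_n=0$. If $m\in\fP$ and $\beta_n\ne0$, then $mn\in\cV$. Define
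\[
\langle F\rangle=\sum_{m\in\fP}\sum_n\beta_nF(mn),\qquad\Phi(w)=\prod_{i=1}^k\lambda\Big(\frac{L_i(w)}{\fe_i}\Big),\qquad\Theta(w)=\prod_{i=1}^k\theta_Q\Big(\frac{L_i(w)}{\fe_i}\Big),
\]
where a factor is zero unless its argument is a positive integer. The sum we want to evaluate is
\begin{equation}\label{e:split}
\langle\nu\Phi\rangle=\langle b\Theta\rangle+\langle\nu(\Phi-\Theta)\rangle+\langle(\nu-b1_\cV)\Theta\rangle=\mathcal M+\cE_1+\cE_2.
\end{equation}

Both error terms are handled by the next lemma. Call $(m,m')\in\fP^2$ \emph{generic} if the $2k$ forms $L_i(w)$, $L_i(wm'/m)$ are pairwise non-proportional. In a non-generic pair, $m$ determines the argument of $m'$ up to $O(1)$ choices. So there are $O(M^2)$ such pairs, including the diagonal.

\begin{mylem}\label{l:disp}
Let $i\in\{0,1\}$, $\w=\w_i\cdots\w_J$ and $Z=Y_i\cdots Y_J$. Let $A,\phi\lesssim1$ be real functions on $\Z^2$, with $A$ supported on $\{v\in\cC:|v|\le\cL T/Z\}$. Put $F(w)=Z^2\,\E A(w\w^{-1})$. For any coefficients $\alpha_m,\alpha'_n\lesssim1$,
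\[
\Big|\sum_{m\in\fP}\sum_n\alpha_m\alpha'_n(F\phi)(mn)\Big|^2\lesssim\frac{T^4}{M^2}+\frac{T^2}{M^2}\sum_{\sigma\in\Sigma}|S_\sigma|,
\]
where $\Sigma$ is a set of rational matrices, $\Lat_\sigma=\Z^2\cap\Z^2\sigma^{-1}$, and
\[
S_\sigma=\sum_{v\in\Lat_\sigma}A(v)A(v\sigma)\sum_{\w\in\Omega(\sigma)}c_{\sigma,\w}\,\phi(v\w)\phi(v\sigma\w'),\qquad c_{\sigma,\w}\lesssim1.
\]
Each $\sigma$ determines a generic pair $(m,m')$. For $\w\in\Omega(\sigma)$, both $\w$ and $\w'=\sigma^{-1}\w[m'/m]$ are values of the random product. Moreover:
\begin{itemize}
\item[(a)] $\|\sigma\|\le\cL$ and $|\Sigma|\lesssim M^{10}$.
\item[(b)] For given $(m,m')$, each $\w$ lies in at most $\cL$ sets $\Omega(\sigma)$. Hence $\sum_\sigma|\Omega(\sigma)|\lesssim M^4Z^2$.
\item[(c)] If $\w\in\Omega(\sigma)$, then $\Z^2\sigma^{-1}\w=(m/m')\Z[i]$ and $\Lat_\sigma\w=m\Z[i]$.
\end{itemize}
\end{mylem}
\begin{proof}
Apply Cauchy--Schwarz in $n$, which takes $\lesssim T^2/M^2$ values, and expand. Since $F\lesssim1$ by Lemma \ref{l:prod}, the non-generic pairs give the first term. For a generic pair, open both copies of $F$ and write $mn=v\w$ and $m'n=v'\w'$. Then
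\[
v'=v\sigma,\qquad\sigma=\w[m'/m]\w'^{-1}.
\]
This gives (c), as $m$ and $m'$ are coprime. So $n\in\Z[i]$ corresponds exactly to $v\in\Lat_\sigma$. Keep the pairs $(\w,\w')$ for which some term is nonzero, and group them by $\sigma$. Their weights $Z^4\Prob(\w)\Prob(\w')$ are $\lesssim1$. The value $\det\sigma=|m'|^2/|m|^2$ determines $(m,m')$.

For a pair that we keep, apply \eqref{e:frame} to $\w$ and $\w'$, with the directions of $mn$ and $m'n$. The rotations and the diagonal matrices cancel, leaving $\sigma=|m'/m|\,gg'^{-1}$. Thus $\|\sigma\|\le\cL$. Since $|m|^2\sigma$ is integral, (a) follows. Two matrices $\sigma_1,\sigma_2$ with the same $m,m',\w$ have $\sigma_1^{-1}\sigma_2\in SL(2,\Z)$, which gives (b).
\end{proof}

\section{Main Term Analysis}
\begin{mythm}\label{t:M}
$\mathcal M\gg T^2/\log T$.
\end{mythm}

For $h\in\Z$ and $t\in\R$, put
\[
\xi_{h,t}(w)=(w/|w|)^h|w|^{it},\qquad\widetilde b(h,t)=\E\,\overline{\xi_{h,t}(w_J)},\qquad K=1+|h|+|t|.
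\]
We need a mean square bound and a pointwise bound for $\widetilde b$. Let $\eta'=C\eta\log T/\log Y$. By \eqref{e:par}, it is as small as we please.

\begin{mylem}\label{l:frost}
For $0\le j\le J$, the density of $w_j$ is $\lesssim|w|^{-2}$. For $j\ge1$, $0<r<\frac12$ and all $w$,
\begin{equation}\label{e:frost}
\Prob(|w_j-w|\le r|w|)\le\cL(Y_j/r)^{\eta'}r^2.
\end{equation}
Consequently $\sum_h\int|\widetilde b|^2dt\lesssim1$, and the part with $K\le K_0$ is at most $\cL K_0^{\eta'}$.
\end{mylem}
\begin{proof}
The density bound follows from $a^\flat\lesssim1$ and Lemma \ref{l:prod}. It implies \eqref{e:frost} for $r\le Y^{-c}$, where $c$ is a small absolute constant.

For larger $r$, take the largest $i\in[1,j]$ with $Y_i\ge r^{-1/c}$. Then $Z=Y_i\cdots Y_j$ satisfies $r^{-1/c}\le Z\le Y_jr^{-4/c}$. Condition on $w_{i-1}$ and rescale it to a unit vector $v$. We may assume that the rescaled $w$ has $|w|\approx Z$. The set
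\[
\{g\in SL(2,\R):\|g\|\le\cL Z,\ |vg-w|\le\tfrac32r|w|\}
\]
has measure at most $\cL r^2Z^2$, since the fibres of $g\mapsto vg$ in it are unipotent segments of length at most $\cL$. By Lemma \ref{l:count}, at most $\cL(r^2Z^2+r^{-4}Z^{2-c_0})\le\cL r^2Z^2$ values of $\w_i\cdots\w_j$ contribute. Each has probability at most $\cL Z^{-2+2\eta}$, and \eqref{e:frost} follows.

The last claims follow from Plancherel's theorem in the coordinates $(\arg w,\log|w|)$. For the second, first convolve with a bump function of radius $c/K_0$.
\end{proof}

\begin{mylem}\label{l:decay}
$|\widetilde b(h,t)|\le\cL\min(K,Y)^{-1/200}$.
\end{mylem}
\begin{proof}
We may assume that $K$ exceeds a large power of $\log T$. Let $j\ge1$ be least with $Y_j^5\le K$, so that either $j=1$ or $K<Y_j^{10}$. Put $\w=\w_j\cdots\w_J$, $Z=Y_j\cdots Y_J\asymp Y_j^2$, and
\[
G(x)=\E\,\xi_{h,t}\big((v_++xv_-)\w\big)\qquad(|x|\le1).
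\]
Then $|\widetilde b(h,t)|\le\E|G(x)|$, where $x$ now denotes the direction of $w_{j-1}$. We first show that
\begin{equation}\label{e:G}
\int_{-1}^1|G(x)|^2dx\le\cL Y_j^{-1/8}.
\end{equation}

Let $\tau=\tau_1+i\tau_2$ be the complex quotient $(v_-\w)/(v_+\w)$. Then $|\tau|\le\cL$, $\tau_2=|v_+\w|^{-2}\approx Z^{-2}$, and $|1+x\tau|\approx1$. Up to a constant, the phase in $G$ is $h\arg(1+x\tau)+t\log|1+x\tau|$. Its derivative is
\[
\frac{h\tau_2+t(\tau_1+x|\tau|^2)}{|1+x\tau|^2}.
\]
Expand \eqref{e:G} with two independent copies $\tau,\tau'$, and put $\Delta=|\tau_1-\tau_1'|$. The points $\tau$ lie in a fixed isometric image of $SL(2,\Z)i\subset\mathbb H$, and each comes from $O(1)$ matrices. Comparing hyperbolic areas gives $\Prob(\Delta\le Y_j^{-1/6})\le\cL Z^{2\eta}Y_j^{-1/6}$, which is acceptable.

Suppose that $\Delta>Y_j^{-1/6}$. Put $K'=|t|+|h|Z^{-2}\gg Y_j$, $\ell=1+x\tau_1$ and $\ell'=1+x\tau_1'$. The difference of the two derivatives has denominator $\approx1$. Its numerator is a cubic polynomial whose coefficients are within $\cL K'Z^{-4}$ of those of
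\[
h\tau_2\ell'^2-h\tau_2'\ell^2+t(\tau_1-\tau_1')\ell\ell'.
\]
Passing from the basis $1,x,x^2$ to $\ell^2,\ell\ell',\ell'^2$ enlarges coefficients by a factor of at most $\cL\Delta^{-2}$. So the largest coefficient $B$ of the numerator satisfies $|B|\ge\Delta^3K'/\cL\ge Y_j^{1/2}/\cL$. Outside $O(1)$ intervals of length $|B|^{-1/4}$, the numerator has size $\gg|B|^{1/4}$. The derivative is a rational function of bounded degree, so the first derivative test bounds the integral by $\cL|B|^{-1/4}$. This proves \eqref{e:G}.

If $j=1$, then $x$ has density $\lesssim1$ by Lemma \ref{l:frost}. If $j\ge2$, cut $[-1,1]$ into intervals of length $r\asymp Y_j^{-11}$. On each, $G$ varies by at most $\cL/Y_j$. By \eqref{e:frost}, each has probability at most $\cL Y_j^{13\eta'}r$. In both cases \eqref{e:G} gives $\E|G(x)|\le\cL Y_j^{-1/20}$.
\end{proof}

Next we expand $\Theta$. For squarefree $d$ coprime to $\cB$, let $G_d=(\Z[i]/d)^\times/(\Z/d)^\times$. In the rest of this section, $\chi$ runs over the primitive characters of the groups $G_d$ with $d\le Q^k$, and $d$ denotes the conductor of $\chi$.

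\begin{mylem}\label{l:local}
If $m\in\fP$ and $\beta_n\ne0$, then $\Theta(mn)=\sum_\chi c_\chi\chi(mn)$, where $c_\chi\ll d^{-1/2}$ and $\sum|c_\chi|^2\le\cL$. The coefficient of the trivial character is $\gg1$.
\end{mylem}
\begin{proof}
Multiply out \eqref{e:theta}. A prime $p\mid\cB$ divides no $L_i(mn)/\fe_i$, so it contributes a constant. For $p\nmid\cB$, the group $G_p$ has $p\pm1$ elements. Each $L_i$ vanishes at exactly one of them, and these $k$ elements are distinct. Also $mn$ is a unit modulo $p$ when $p\le Q$. For nonempty $S$, the function $\prod_{i\in S}(1-p1_{p\mid L_i})/(p-1)$ on $G_p$ has mean $O(p^{-2})$ and all Fourier coefficients $O(1/p)$. Hence $c_\chi\ll\prod_{p\mid d}(C/p)$. There are at most $d$ characters of conductor $d$, so both upper bounds follow. As $Q\to\infty$, the coefficient of the trivial character tends to
\[
\prod_{p\mid\cB}\Big(1-\frac1p\Big)^{-k}\prod_{p\nmid\cB}\Big(1-\frac1p\Big)^{-k}\Big(1-\frac k{|G_p|}\Big)>0.\qedhere
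\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:M}]
By Lemma \ref{l:local} and Fourier inversion,
\begin{equation}\label{e:M}
\mathcal M=\frac{T^2}{4\pi^2c_\cV}\sum_\chi\sum_h\int c_\chi\,\widetilde b(h,t)\,A\,B\,dt,
\end{equation}
where
\[
A=\sum_{m\in\fP}\frac{\chi\xi_{h,t}(m)}{|m|^2},\qquad B=\sum_n\frac{\beta_n\,\chi\xi_{h,t}(n)}{|n|^2}.
\]
Let $l$ be the least integer with $M^l\ge T$. It depends only on the exponent of $M$. On any set of triples $(\chi,h,t)$, H\"older's inequality gives
\begin{equation}\label{e:holder}
\|c_\chi\widetilde bAB\|_1\le\|c_\chi\widetilde b\|_\infty^{1/l}\,\|c_\chi\widetilde b\|_2^{1-1/l}\,\|A^l\|_2^{1/l}\,\|B\|_2.
\end{equation}
Both $A^l$ and $B$ split into at most $\cL$ sums $\sum_{|n|\asymp N}u_n\chi\xi_{h,t}(n)$ over primitive vectors $n$, with $|u_n|\le\cL N^{-2}$ and $N\ge T/(\cL M)$.

\emph{Frequencies $K>Y$.} Let $Z=T/X$. Each derivative of $b$ in $\log|w|$ costs a factor $O(H)$, and each derivative in $\arg w$ costs at most $\cL HZ^2$. By partial integration we may restrict to $|t|\le H^2$ and $|h|\le H^2Z^2$. The arguments of primitive vectors with $|n|\asymp N$ are $\gg N^{-2}$ apart. The large sieve in $h$, for fixed $\chi$ and $t$, therefore gives $\|A^l\|_2,\|B\|_2\le H^{O(1)}$. By Lemmas \ref{l:frost}--\ref{l:local}, \eqref{e:holder} is $\lesssim H^{O(1)}Y^{-1/(200l)}$. This is $O(T^{-c})$ by \eqref{e:par}.

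\emph{Frequencies $K\le Y$.} Let $W_1$ be a smooth radial majorant of an annulus. Splitting into residue classes and comparing with an integral gives
\[
\sum_nW_1(n/N)\,\chi\xi_{h,t}(n)\overline{\chi'\xi_{h',t'}(n)}\ll\frac{N^21_{\chi=\chi'}1_{h=h'}}{(1+|t-t'|)^2}+NY^{O(1)}.
\]
By duality, $\|A^l\|_2,\|B\|_2\le\cL$ on this range. So on the set where $K\asymp K_0$ and $d\asymp d_0$, \eqref{e:holder} is at most
\[
\cL\big(K_0^{-1/200}d_0^{-1/2}\big)^{1/l}K_0^{\eta'}\le\cL(K_0d_0)^{-c}.
\]
For a large constant $C_3$, we may thus restrict \eqref{e:M} to $K,d\le(\log T)^{C_3}$ at a cost of $O(T^2/\log^2T)$.

On this last range, (P3) and partial summation give
\[
B=c_3\,1_{\chi=1}\int_{\mathcal N}\xi_{h,t}(n)\frac{dn}{|n|^2}+O\big(e^{-c\sqrt{\log T}}\big),
\]
with a constant $c_3>0$. The integral vanishes for $h\ne0$, and is at most $\cL/(1+|t|)$ for $h=0$. By Lemma \ref{l:decay} and the rapid decay for $|t|>H^2$, we may restore all $(h,t)$ in this main term at the same cost. Undoing the Fourier inversion, we find
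\[
\mathcal M=c_3c_{\mathrm{triv}}\sum_{m\in\fP}\int_{\mathcal N}b(mn)\,dn+O\Big(\frac{T^2}{\log^2T}\Big),
\]
where $c_{\mathrm{triv}}\gg1$ is the coefficient of the trivial character. Each integral equals $T^2/(c_\cV|m|^2)$, and the theorem follows.
\end{proof}

\section{Estimating $\cE_1^2$ and $\cE_2^2$}
\begin{mythm}\label{t:E}
$\cE_1^2\lesssim T^4Q^{-1/4}$ and $\cE_2^2\lesssim T^4Q^{O(1)}U^{-2/11}$.
\end{mythm}

\subsection*{Bounding $\cE_1^2$}
Apply Lemma \ref{l:disp} with $i=1$, so that $Z\asymp Y^2$. Take
\[
A(v)=(T/Z)^2\,\Prob(v_0\w_0=v),\qquad F=\nu,\qquad\phi=\Phi-\Theta.
\]
Fix $\sigma$. The product $A(v)A(v\sigma)$ is supported on the convex set
\[
\cK=\{v\in\cC\cap\cC\sigma^{-1}:|v|\le\cL T/Z\}.
\]
By (c), $\Lat_\sigma$ has index $|m|^2$, so $\cK$ contains $\lesssim N_1=T^2/(ZM)^2$ of its points. The factor $A(v)A(v\sigma)$ does not depend on $\w$, and Cauchy--Schwarz removes it:
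\begin{equation}\label{e:second}
|S_\sigma|^2\lesssim N_1\sum_{\w,\tilde\w\in\Omega(\sigma)}\Big|\sum_{v\in\cK\cap\Lat_\sigma}\phi(v\w)\phi(v\sigma\w')\phi(v\tilde\w)\phi(v\sigma\tilde\w')\Big|.
\end{equation}

The inner sum involves $4k$ linear forms in $v$, all positive on $\cK$. The $2k$ forms belonging to $\w$ are pairwise non-proportional, because $(m,m')$ is generic. The same holds for $\tilde\w$.

Fix $\w$, and write $L_i(w)=w\mathbf l_i$ with $\mathbf l_i$ a column. Suppose $v\tilde\w\mathbf l_i$ is proportional to a given form belonging to $\w$. Then the column $\tilde\w\mathbf l_i$ is determined up to sign. Its length is $\approx Z$, since $L_i(v_+\tilde\w)\approx Z$. This leaves at most $\cL$ matrices $\tilde\w$ of norm at most $\cL Z$. The same argument applies to $\tilde\w'$, which determines $\tilde\w$. So for all but $\cL|\Omega(\sigma)|$ pairs $(\w,\tilde\w)$, the $4k$ forms are pairwise non-proportional. For the exceptional pairs we use the trivial bound $\lesssim N_1$.

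For any other pair, the summand is supported on the sublattice of $\Lat_\sigma$ where the $4k$ forms, divided by the respective $\fe_i$, are integral. This sublattice contains $q_0\Lat_\sigma$. In a reduced basis of it, the forms have coefficients at most $Y^{O(1)}$, and $\cK$ becomes a convex subset of $[-T,T]^2$ of area $\lesssim N_1$. The contents are $O(1)$. Indeed, $\Lat_\sigma\w=m\Z[i]$ and $\Lat_\sigma\sigma\w'=m'\Z[i]$, and $L_i(m\Z[i])=L_i(\Z^2)$ because the prime $|m|^2$ does not divide $\cB$.

Expand the four copies of $\phi=\Phi-\Theta$, and apply Theorem \ref{t:weight} to the sixteen resulting sums. Their main terms cancel, so the inner sum in \eqref{e:second} is $\lesssim N_1Q^{-1/2}$. Thus
\[
|S_\sigma|\lesssim N_1\big(|\Omega(\sigma)|^{1/2}+Q^{-1/4}|\Omega(\sigma)|\big).
\]
By (a) and (b), $\sum_\sigma|\Omega(\sigma)|^{1/2}\lesssim M^7Z$. Therefore
\[
\cE_1^2\lesssim T^4\big(M^{-2}+M^3Z^{-1}+Q^{-1/4}\big)\ll T^4Q^{-1/4}.
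\]

\subsection*{Bounding $\cE_2^2$}
Now let $A=a-a^\flat1_\cV$. This function is $\lesssim1$, and is supported on primitive vectors $v\in\cC$ with $|v|\asymp X$.

\begin{mylem}\label{l:disc}
For every convex set $\cK$ and every class $r\bmod q$ with $q\le H$,
\[
\sum_{v\in\cK,\ v\equiv r\,(q)}A(v)\lesssim X^2/H.
\]
\end{mylem}
\begin{proof}
Let $\varrho$ be the proportion of $\g\in\G/\G(q)$ with $x_1\g\equiv r\bmod q$. In the sum of $a$, replacing $1_\cK$ by $1_\cK*\varkappa$ costs $\lesssim X^2/H$. Apply Lemma \ref{l:count} to $W(g)(1_\cK*\varkappa)(Xx_1g)$, which is $O(H)$-Lipschitz. With an error $\lesssim H^{O(1)}X^{2-c_0}$, the sum of $a$ becomes
\[
\varrho\sum_va(v)(1_\cK*\varkappa)(v)=\varrho\,c_\cV\int_\cK a^\flat.
\]
By Proposition \ref{p:strong}, the closure of $\G$ is transitive on the primitive vectors of $\widehat\Z^2$ congruent to $x_1$ modulo $q_0$. Hence $\varrho c_\cV$ is the density of $\{v\in\cV:v\equiv r\bmod q\}$. M\"obius inversion and lattice point counting therefore give the same main term for the sum of $a^\flat1_\cV$, with an error $\lesssim H^{O(1)}X$. Both errors are acceptable by \eqref{e:par}.
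\end{proof}

Apply Lemma \ref{l:disp} with $i=0$, so that $Z=T/(UM)$ and $F=\nu-b1_\cV$. On the support of $F$, the function $\Theta$ is a sum of at most $Q^k$ bounded functions with periods at most $q_0Q^k$. Split $m$ and $n$ into residue classes, and absorb these into the coefficients. We may then take $\phi=1$:
\begin{equation}\label{e:E2}
\cE_2^2\lesssim Q^{O(1)}\Big(\frac{T^4}{M^2}+\frac{T^2}{M^2}\sum_\sigma|\Omega(\sigma)|\,|C_\sigma|\Big),\qquad C_\sigma=\sum_{v\in\Lat_\sigma}A(v)A(v\sigma).
\end{equation}
We use the following consequence of Lemma \ref{l:count}. If a subgroup of $SL(2,\Z)$ has index $I$ and contains a principal congruence subgroup of level $O(M^4)$, then each of its cosets has
\begin{equation}\label{e:coset}
\lesssim Z^2/I\quad\text{elements of norm at most }\cL Z.
\end{equation}
Write $p=|m|^2$, $p'=|m'|^2$ and $D=U^{1/11}$.

First suppose that $\Lat_\sigma$ has a nonzero vector of length at most $M/D$. Such a vector lies in only one lattice of index $p$, so for given $m$ there are $O(M^2/D^2)$ such lattices. By (c) and \eqref{e:coset}, each arises from $\lesssim Z^2/M^2$ matrices $\w$. By (b), these $\sigma$ have $\sum|\Omega(\sigma)|\lesssim M^4Z^2/D^2$. Non-parallel vectors of $\Lat_\sigma$ of length $O(X)$ make an angle $\gg p/X^2$. As $A$ is supported on primitive vectors, it follows that $C_\sigma\lesssim U^2$. So these $\sigma$ contribute $\lesssim T^4D^{-2}$ to the bracket in \eqref{e:E2}.

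For any other $\sigma$, let the rows of $g$ be a reduced basis of $\Lat_\sigma$, and put $g'=g\sigma$. Both matrices are integral, of norm at most $M_1=\cL DM$, and together they determine $\sigma$. Since $\|g^{-1}\|\ll D/M$, we have
\[
C_\sigma=C(g,g'):=\sum_{u\in\Z^2,\ |u|\le U_1}A(ug)A(ug'),\qquad U_1=\cL DU.
\]
By (c), $\Omega(\sigma)$ lies in one coset of the stabilizer of the lattice $(m/m')\Z[i]$. This is also the stabilizer of $m\overline{m'}\Z[i]$, so it has level $pp'$ and index $(p+1)(p'+1)$. Hence $|\Omega(\sigma)|\lesssim Z^2/M^4$ by \eqref{e:coset}.

We now let $g$ and $g'$ run independently over all integral matrices of norm at most $M_1$. Then
\[
\sum_{g,g'}|C(g,g')|^2=\sum_{|u|,|u'|\le U_1}\Big|\sum_gA(ug)A(u'g)\Big|^2.
\]
There are $\lesssim U_1^2$ linearly dependent pairs $(u,u')$, and they contribute $\lesssim U_1^2M_1^8$.

For an independent pair put $q=|\det(u,u')|\le U_1^2$. The map $g\mapsto(v,v')=(ug,u'g)$ is injective. Its image is the intersection of a convex set with a lattice containing $q\Z^4$. For each of the $O(X^2)$ relevant $v'$, the vector $v$ therefore runs over at most $q^2$ classes modulo $q$ in a convex set. Lemma \ref{l:disc} bounds the sum over $g$ by $\lesssim q^2X^4/H\le U^{O(1)}M^4/H$. By \eqref{e:par}, these pairs contribute $O(M^8)$ in total.

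By Cauchy--Schwarz, $\sum_{g,g'}|C(g,g')|\lesssim U_1M_1^8\lesssim D^9UM^8$. The remaining $\sigma$ thus contribute
\[
\lesssim\frac{T^2}{M^2}\cdot\frac{Z^2}{M^4}\cdot D^9UM^8=\frac{T^4D^9}U=T^4D^{-2}
\]
to the bracket in \eqref{e:E2}. This completes the proof of Theorem \ref{t:E}.

\section{Conclusion}
\begin{proof}[Proof of Theorem \ref{t:gen}]
By Theorem \ref{t:E} and \eqref{e:par}, both errors in \eqref{e:split} are $O(T^{2-c})$. Theorem \ref{t:M} then gives $\langle\nu\Phi\rangle\gg T^2/\log T$. By Lemma \ref{l:prod}, each point $w=mn$ contributes at most $\cL T^{2-2\delta}$ in absolute value. So at least $T^{2\delta}/\cL$ points make a nonzero contribution.

Each of them lies in $x_1\G$ and has $|w|\approx T$. The numbers $L_i(w)/\fe_i$ are prime, because $\lambda$ is supported on the primes. Finally, $|w|^2=\fe_0|m|^2|n'|^2$, where $|m|^2\le4M^2<|w|^{\epsilon_0}$ and $|n'|^2$ are prime. Renaming $\cL T$ as $T$ finishes the proof.
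\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:gen} with $\epsilon_0=\frac12$ and the four forms $c$, $d$, $d-c$, $d+c$. By primitivity there is $x_1\in\cO$ with $(f(x_1),\cB)=1$. For the area and the product, none of the forms vanishes at $x_1$. For $f=z$, we arrange this by moving $x_1$ by an element of $\G(\cB)$. A nonzero polynomial has $O(T)$ integral zeros with $|w|\le T$, and $2\delta>1$. So the points given by Theorem \ref{t:gen} are Zariski dense.

\textbf{Hypotenuses:} Here $\fe_0=1$, so $z=pp'$.

\textbf{Areas:} Here $\fe_1\fe_2\fe_3\fe_4=6$, so $|xy|/12=p_1p_2p_3p_4$.

\textbf{Product of Coordinates:} Here $\fe_0\fe_1\fe_2\fe_3\fe_4=30$, so
\[
|xyz|/60=p_1p_2p_3p_4\,pp'.
\]
In the other direction, off finitely many lines all five factors $|c|$, $|d|$, $|d\pm c|$, $c^2+d^2$ exceed $30$. There $xyz/60$ has at least five prime factors, so $R_0\ge5$.
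\end{proof}

\end{document}
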